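\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\bD}{\mathbf D}
\newcommand{\RR}{\mathsf R}
\newcommand{\cc}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[1]{\langle #1\rangle}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\DeclareMathOperator{\PE}{PE}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\conv}{conv}
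\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title{The ADE classification via superconformal Moore--Tachikawa TQFTs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simple, simply connected complex group $G$, we construct the $2$-dimensional topological quantum field theory (TQFT) that is expected to compute the three-parameter superconformal indices of class $\mathcal S$. It is characterized by the Moore--Tachikawa sewing and disc axioms, together with compatibility with the elliptic Ruijsenaars operators. Its amplitudes are shown to be integral power series in $p$, $q$, $t^{1/2}$ and $pq/t$, symmetric in $p$ and $q$.

We then compute the Coulomb limit of every amplitude. If $G$ is simply laced, it is the Hilbert series of the Hitchin base of the punctured curve. Otherwise the amplitude of the pair of pants has a Coulomb limit with a negative coefficient. The Hitchin base and the ADE classification of $6$-dimensional superconformal field theories are thereby recovered from axioms that mention neither.
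\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}
Moore and Tachikawa \cite{MT} conjectured that a complex simple group $G$ determines a $2$-dimensional TQFT with values in Hamiltonian varieties. Surfaces are sewn by Hamiltonian reduction, and a disc is sewn in by restricting a moment map to a Kostant slice. The conjecture is extracted from a putative $6$-dimensional superconformal field theory. Its compactification on a punctured surface is a $4$-dimensional theory \emph{of class $\mathcal S$}, and the TQFT records the Higgs branch of the latter. Scheme-valued forms of the TQFT are due to Ginzburg--Kazhdan \cite{GK} and Braverman--Finkelberg--Nakajima \cite{BFN}, and Arakawa \cite{Ar} lifted the genus zero part to vertex algebras. Crooks and Mayrand \cite{CM} traced the TQFT structure to multiplication in an abelian symplectic groupoid. They also stress that the conjecture tests the existence of the $6$-dimensional theories.

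Two central predictions about those theories are untouched by these constructions. The theories should exist only for $G$ of type $A$, $D$ or $E$ (see \cite{CDY,Ta}), whereas the constructions work for all $G$. A theory of class $\mathcal S$ should also have a second branch of vacua, the Coulomb branch, equal to the base of a Hitchin system \cite{GMN}. The natural invariant that sees both branches is the \emph{superconformal index}, a series in three parameters $p,q,t$. It appears alongside the Higgs branch in Tachikawa's survey \cite{Ta}.

Gadde--Pomoni--Rastelli--Razamat \cite{GPRR} proposed that the indices of class $\mathcal S$ form a TQFT. At $p=0$ it is described by Macdonald polynomials \cite{GRRY}, but this specialization discards the Coulomb branch. Gaiotto--Rastelli--Razamat \cite{GRR} argued on physical grounds that the full TQFT of type $A$ is diagonalized by eigenfunctions of the elliptic Ruijsenaars operators. Our axioms and our formula \eqref{eq:amplitude} are modeled on their work. In type $A$, the eigenfunctions were constructed by Langmann--Noumi--Shiraishi \cite{LNS}; see also \cite{RR}. Computations of eigenfunctions and indices can be found in \cite{Raz,KNR,DZ}. We know of no earlier proof that the formula defines an integral power series for general $G$, nor of an earlier derivation of its Coulomb limit.

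\subsection{Overarching principle}
The Coulomb branch is encoded in the disc. Sewing in a disc evaluates an eigenfunction at the point $t^{\rho^\vee}$ of a maximal torus, and this point escapes to infinity in the Coulomb limit. On the way it meets $\hgt\alpha$ affine walls for each positive root $\alpha$. Each wall contributes a factor that depends on the height of the \emph{coroot} $\alpha^\vee$. These factors telescope to the Hitchin base when the two heights always agree, that is, when $G$ is simply laced.

\subsection{Superconformal TQFTs}
Let $G$ be simple and simply connected, with maximal torus $T$, roots $R\supset R_+$, Weyl group $W$, adjoint character $\chi$, and fundamental degrees $d_1,\dots,d_r$. Write $\hgt\alpha=\pr{\alpha,\rho^\vee}$ and $\hgt\alpha^\vee=\pr{\rho,\alpha^\vee}$. We use four parameters subject to
\[
pq=st,
\]
and set $\V_n\coloneqq(\Rep(G^n)\otimes\Z((q)))[[t^{1/2},s]]$. Let $\PE$ be the plethystic exponential, which turns sums into products and sends a monomial $u$ to $(1-u)^{-1}$. Put
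\[
V\coloneqq\PE\Big[\frac{s-t-p-q+2pq}{(1-p)(1-q)}\chi\Big],\quad
K\coloneqq\PE\Big[\frac{t(1-s)}{(1-p)(1-q)}\chi\Big],\quad
K_0\coloneqq\PE\Big[\sum_{i=1}^r\frac{t^{d_i}(1-s)}{(1-p)(1-q)}\Big].
\]
The counterpart of Hamiltonian reduction is the pairing
\[
(\varphi,\varphi')\coloneqq\int\varphi(z)\varphi'(z^{-1})V(z)\,dz
\]
on $\V_1$, where $dz$ is the Haar probability measure on a maximal compact subgroup. Call $\varphi\in\V_1$ \defn{finite} if the coefficient of each power of $s$ in $\varphi/K$ involves only finitely many irreducible characters. For such $\varphi$, the counterpart of restriction to the Kostant slice is
\[
\capp(\varphi)\coloneqq K_0\cdot(\varphi/K)(t^{\rho^\vee})\in\Z((q))((t^{1/2}))[[s]].
\]
Finally, the invariant polynomials in a moment map are replaced by the elliptic Ruijsenaars operators with step $q$, nome $p$ and coupling $s$. We recall these in Section~\ref{sec:operators}, and normalize them so that they act on $\V_1$.

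\begin{definition}\label{def:tqft}
A \defn{superconformal TQFT} of type $G$ is a family of elements $\I_{g,n}\in\V_n$, one for each surface of genus $g$ with $n$ boundary circles and $2g-2+n>0$, with the following properties.
\begin{enumerate}[label=(T\arabic*)]
\item Each $\I_{g,n}$ is symmetric in its $n$ variables.
\item Sewing two boundary circles, of one surface or of two, corresponds to contracting the two variables by $(\cdot,\cdot)$.
\item The result of applying an elliptic Ruijsenaars operator to $\I_{g,n}$ does not depend on the variable in which it is applied.
\item If the contraction $\varphi\star\varphi'$ of $\I_{0,3}$ with $\varphi,\varphi'\in\V_1$ is finite, then $\capp(\varphi\star\varphi')=(\varphi,\varphi')$.
\end{enumerate}
\end{definition}

\begin{mtheorem}\label{main:1}
There is exactly one superconformal TQFT of type $G$. Each $\I_{g,n}$ is a power series in non-negative powers of $p$, $q$, $s$ and $t^{1/2}$ whose coefficients are virtual characters of $G^n$. It is invariant under $p\leftrightarrow q$.
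\end{mtheorem}

At $s=0$ we recover the Macdonald index. Its specialization $q=0$ is the known Hall--Littlewood expression for the Hilbert series of the genus zero Moore--Tachikawa schemes \cite{GRRY,CHMZ,BFN}.

\subsection{The Hitchin base and the ADE classification}
Main Theorem \ref{main:1} also allows us to set $t=0$ while keeping $s$ and $q$. For $d\geq2$, let $\mathsf m_d$ be the number of $i$ with $d_i=d$, and define
\begin{equation}\label{eq:ed}
\mathsf e_d\coloneqq\sum_{\alpha\in R_+:\ \hgt\alpha^\vee=d-1}\hgt\alpha\ -\sum_{\alpha\in R_+:\ \hgt\alpha^\vee=d}(\hgt\alpha-1).
\end{equation}
We write $(u;q)\coloneqq\prod_{j\geq0}(1-uq^j)$.

\begin{mtheorem}\label{main:2}
For every $G$, $g$ and $n$ with $2g-2+n>0$, we have
\[
\I_{g,n}\big|_{t=0}=\prod_{d\geq2}\left(\frac{(qs^{d-1};q)}{(s^d;q)}\right)^{(g-1)\mathsf m_d+(2g-2+n)\mathsf e_d}.
\]
\end{mtheorem}

The \defn{Coulomb limit} $\I^{\mathrm C}_{g,n}\in\Z[[s]]$ is obtained by also setting $q=0$. For a physical theory, it should be the Hilbert series of the Coulomb branch \cite{GRRY}. On the other hand, let $\Sigma$ be a smooth projective curve of genus $g$ with a reduced divisor $Z$ of degree $n$. The Hitchin base for Higgs fields with nilpotent residues along $Z$ is
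\[
\mathcal B_{g,n}\coloneqq\bigoplus_{i=1}^rH^0\big(\Sigma,\omega_\Sigma^{d_i}((d_i-1)Z)\big),
\]
where linear functions on the $i$th summand have degree $d_i$.

\begin{mtheorem}\label{main:3}
If $G$ is simply laced, then every $\I^{\mathrm C}_{g,n}$ is the Hilbert series of $\C[\mathcal B_{g,n}]$. If $G$ has lacing number $\ell$, then
\[
\I^{\mathrm C}_{0,3}=1-(\ell-1)s^2+O(s^3).
\]
In particular, $\I^{\mathrm C}_{0,3}$ is the Hilbert series of a graded vector space if and only if $G$ is of type $A$, $D$ or $E$.
\end{mtheorem}

These are statements about formal power series, for surfaces with maximal punctures. We neither assume nor prove the existence of any quantum field theory in dimension four or six.

\subsection{Organization}
Section \ref{sec:operators} describes the elliptic Ruijsenaars operators by their poles, and shows that they extend to $s=t=0$. Their eigenfunctions are constructed in Section \ref{sec:eigen}, and evaluated at $t^{\rho^\vee}$ in Section \ref{sec:disc}. The main theorems are deduced in Section \ref{sec:tqft}.

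\section{Elliptic Ruijsenaars operators}\label{sec:operators}

We first recall the operators of Komori--Hikami. We then characterize their span by residue conditions, in the manner of Ginzburg--Kapranov--Vasserot \cite{GKV} and Rains \cite{Ra}. This gives self-adjointness and a symmetry $s\leftrightarrow t$, both familiar in type $A$. The symmetry lets us extend the operators to $s=t=0$ by Hartogs' theorem.

\subsection{Notation and conventions}
Outside of formal expansions, $p$ and $q$ are complex numbers with $|p|<1$ and $0<|q|<1$. The \defn{coupling} $k$ is one of $s,t$, and $k'=pq/k$ is the other. The parameters are \defn{generic} if $p,q,k$ are multiplicatively independent. Set
\[
\theta(u)\coloneqq(u;p)(p/u;p),\qquad (u;p,q)\coloneqq\prod_{a,b\geq0}(1-up^aq^b),\qquad \Gamma(u)\coloneqq\frac{(pq/u;p,q)}{(u;p,q)},
\]
so that $\theta(pu)=-u^{-1}\theta(u)$ and $\Gamma(qu)=\theta(u)\Gamma(u)$. On $T$, define
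\[
L_u\coloneqq\prod_{\alpha\in R}(uz^\alpha;p,q),\qquad \Gamma_k\coloneqq\frac{L_{k'}}{L_k}=\prod_{\alpha\in R}\Gamma(kz^\alpha),\qquad \Delta_k\coloneqq\prod_{\alpha\in R}\frac{\Gamma(kz^\alpha)}{\Gamma(z^\alpha)}.
\]
A \defn{mirror} is a component of a hypersurface $z^\alpha=p^aq^b$ in $T$, where $\alpha\in R$ and $a,b\in\Z$.

Let $Q^\vee$ be the coroot lattice, $Q^\vee_+$ its set of dominant elements, and $\mathfrak a\coloneqq Q^\vee\otimes\mathbb R$. For $\mu\in Q^\vee$, put $(\tau^\mu\varphi)(z)\coloneqq\varphi(q^\mu z)$. An affine root $\gamma=(\alpha,j)$ is the function $\pr{\alpha,y}+j$ on $\mathfrak a$; its zero set is a \defn{wall}. Put $z^\gamma\coloneqq q^jz^\alpha$. The affine Weyl group acts on $T$ by $s_\gamma z=\alpha^\vee(z^\gamma)^{-1}z$. We say that $z$ \defn{lies over} $y\in\mathfrak a$ if $|z^\eta|=|q|^{\pr{\eta,y}}$ for all weights $\eta$. The fundamental alcove is $A$, and $w_C$ is the element taking $A$ to an alcove $C$.

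We will use the $W$-equivariant maps
\[
B(y)\coloneqq\sum_{\alpha\in R_+}\pr{\alpha,y}\alpha,\qquad
\delta(y)\coloneqq\sum_{\alpha\in R_+}\tfrac12\big(\lfloor\pr{\alpha,y}\rfloor+\lceil\pr{\alpha,y}\rceil\big)\alpha.
\]
Thus $\delta$ is constant on alcoves, $\delta(A)=\rho$, and $\delta(y+\nu)=\delta(y)+B(\nu)$ for coweights $\nu$. Also $B(\alpha^\vee)=h_\alpha\alpha$ for an integer $h_\alpha$.

\subsection{The operators of Komori--Hikami}
For $\gamma=(\alpha,j)$, write $u=z^\gamma$ and $\xi=k^{-\pr{\rho,\alpha^\vee}}$, and set
\[
\RR(\gamma)\coloneqq\frac{\theta(ku)}{\theta(u)}-\frac{\theta(k)\theta(\xi u)}{\theta(\xi)\theta(u)}\,s_\gamma.
\]
Let $C$ be a dominant alcove. Let $\gamma_1,\dots,\gamma_l$ be the affine roots, positive on $C$, of the successive walls crossed by a minimal gallery from $A$ to $C$. Put $\RR_C\coloneqq\RR(\gamma_l)\cdots\RR(\gamma_1)$.

\begin{theorem}[Komori--Hikami \cite{KH}, following Cherednik \cite{Ch1}]\label{thm:KH}
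The operator $\RR_C$ does not depend on the gallery, and $\RR(\gamma)\RR(-\gamma)$ is a scalar. The operators $D_\omega\coloneqq\tau^\omega\RR_{A+\omega}$, for $\omega\in Q^\vee_+$, preserve $W$-invariant meromorphic functions and satisfy $D_\omega D_{\omega'}=D_{\omega+\omega'}$.
\end{theorem}

See \cite[Sections 3 and 5]{Ko} or \cite[Theorems 6.2 and 6.3]{Cha2}; we have moved the translation to the left. The restrictions of the $D_\omega$ to invariant functions are the \defn{elliptic Ruijsenaars operators} with coupling $k$.

If $\gamma$ is a simple affine root and $C'=w_Cs_\gamma A$, then
\begin{equation}\label{eq:fold}
(\RR(w_{C'}\gamma)\varphi)\circ w_{C'}=S_\gamma(\varphi\circ w_C),\qquad
S_\gamma\coloneqq\frac{\theta(kz^\gamma)}{\theta(z^\gamma)}s_\gamma-\frac{\theta(k)\theta(\xi z^\gamma)}{\theta(\xi)\theta(z^\gamma)},
\end{equation}
where $\xi$ is the parameter of $w_{C'}\gamma$. Hence $\varphi\mapsto(\RR_C\varphi)\circ w_C$ is a product of operators $S_\gamma$ along a reduced word for $w_C$. For $C=A+\omega$, this product is $D_\omega$.

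\begin{lemma}\label{lem:RC}
Let the parameters be generic, and write $\RR_C=\sum_{\mu\in Q^\vee}r_\mu\tau^\mu$ on invariant functions.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $r_0=\prod_i\theta(kz^{\gamma_i})/\theta(z^{\gamma_i})$. If $\mu\neq0$ and $r_\mu\neq0$, then $C+\mu$ is $W$-conjugate to an alcove strictly below $C$ in the Bruhat order, and $y+\mu\in\conv(Wy)$ for $y\in C$.
\item For every coweight $\nu$, we have $r_\mu(p^\nu z)=k^{-\pr{\delta(C)-\rho+B(\mu),\nu}}r_\mu(z)$.
\item The poles of $r_\mu$ are simple and lie on mirrors. Along a mirror $z^\alpha=p^aq^b$, the function $r_\mu+k^{-h_\alpha ab'}r_{\mu'}$ is regular, where $b'=b+\pr{\alpha,\mu}$ and $\mu'=\mu-b'\alpha^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), expand the product of the $S_\gamma$ as a sum over subwords. The last assertion holds because reflecting a point $y'$ in a wall that separates it from $A$ keeps it in $\conv(Wy')$.

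We prove (ii) by induction. Let $C'$ be obtained from $C$ by crossing the wall of $\gamma=(\alpha,-j)$, with $\alpha\in R_+$. The first term of $\RR(\gamma)$ keeps $\mu$ and adds $\alpha=\delta(C')-\delta(C)$ to the weight $\delta(C)-\rho+B(\mu)$. The second replaces $\mu$ with $s_\alpha\mu-j\alpha^\vee$, and the weight with
\[
s_\alpha(\delta(C)-\rho+B(\mu))-\pr{\rho,\alpha^\vee}\alpha=\delta(C')-\rho+B(s_\alpha\mu-j\alpha^\vee).
\]

By (ii), it suffices to prove (iii) for $a=0$. Each $\RR(\gamma)$ preserves the functions that are regular along all mirrors with $a=0$. At a very general point $z$ of such a mirror, two of the points $q^\mu z$ are $W$-conjugate only if they form a pair $\{\mu,\mu'\}$. Invariant Laurent polynomials separate non-conjugate points to any order, so the contribution of each pair to $\RR_C\varphi$ is regular by itself. Choosing $\varphi$ with constant, and then linear, jet gives (iii).
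\end{proof}

\subsection{A description by residues}
For $\mu\in Q^\vee$, put
\[
\cc^k_\mu\coloneqq\prod_{\alpha\in R}\ \prod_{0\leq j<\pr{\alpha,\mu}}\frac{\theta(kq^jz^\alpha)}{\theta(q^jz^\alpha)}.
\]
The functional equation of $\Gamma$ gives
\begin{equation}\label{eq:gauge}
\frac{\Gamma_k}{\tau^\mu\Gamma_k}=\frac{\cc^{k'}_\mu}{\cc^k_\mu},\qquad
\cc^k_\mu\Delta_k=\prod_{\alpha\in R}\frac{\Gamma(kq^{\max(\pr{\alpha,\mu},0)}z^\alpha)}{\Gamma(q^{\max(\pr{\alpha,\mu},0)}z^\alpha)}.
\end{equation}
Let $\D_k$ be the space of $W$-invariant finite sums $\sum_\mu a_\mu\tau^\mu$, with $a_\mu$ meromorphic on the adjoint torus, such that:
\begin{enumerate}[label=(D\arabic*)]
\item $a_\mu/\cc^k_\mu$ is regular off the mirrors, and invariant under $z\mapsto p^\nu z$ for all coweights $\nu$;
\item the $a_\mu$ satisfy the conclusion of Lemma \ref{lem:RC}(iii).
\end{enumerate}
Given (D1), it is enough to check (D2) along mirrors with $a=0$.

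\begin{proposition}\label{prop:Dk}
Let the parameters be generic.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The $D_\omega$ form a basis of $\D_k$. The operator $D_\omega$ is supported in $\conv(W\omega)$ and has $a_\omega=\cc^k_\omega$.
\item We have $\Gamma_k\D_k\Gamma_k^{-1}=\D_{k'}$.
\item Every element of $\D_k$ satisfies $(a_\mu\Delta_k)(z)=(a_\mu\Delta_k)(q^{-\mu}z^{-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Lemma \ref{lem:RC} and $W$-invariance, $D_\omega$ will lie in $\D_k$ once we show that $a_\mu$ is divisible by the numerator of $\cc_\mu^k$ for dominant $\mu$. A subword contributing to $a_\mu$ determines a gallery from $A$ to an alcove whose closure contains $-\mu$. By \eqref{eq:fold}, its contribution has a factor $\theta(kz^\gamma)$ for each passage from $\gamma>0$ to $\gamma<0$. Such a passage occurs for every $\gamma=(\alpha,j)$ with $\alpha\in R_+$ and $0\leq j<\pr{\alpha,\mu}$, as required.

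Now take any element of $\D_k$, and a dominant $\mu$ of maximal length in its support. Suppose that $a_\mu$ has a pole along $z^\alpha=q^{-j}$ with $\alpha\in R_+$. By (D2), $\mu'=s_\alpha\mu+j\alpha^\vee$ is a different element of the support. Hence $0\leq j<\pr{\alpha,\mu}$, and $\cc^k_\mu$ has the same pole. It follows that $a_\mu/\cc^k_\mu$ is holomorphic on a compact complex torus, and so constant. Subtract a multiple of $D_\mu$ and repeat.

(ii) This follows from \eqref{eq:gauge}, as $\Gamma_k$ is invariant, has neither zeros nor poles along mirrors, and satisfies $\Gamma_k\Gamma_{k'}=1$.

(iii) Encode an operator by the kernel $\kappa(z,q^\mu z)\coloneqq(a_\mu\Delta_k)(z)$, and consider the involution $\kappa(z,z')\mapsto\kappa(z'^{-1},z^{-1})$. By \eqref{eq:gauge}, it replaces $a_\mu/\cc_\mu^k$ by its pullback under $z\mapsto q^{-\mu}z^{-1}$. It therefore preserves (D1).

The function $\Delta_k$ has a simple zero along $z^\alpha=q^b$ for $b\neq0$, and a double zero for $b=0$. Along these mirrors, (D2) says that $\kappa$ is regular and $\kappa(z,s_\alpha z')=-\kappa(z,z')$. By $W$-invariance, the latter is equivalent to $\kappa(s_\alpha z,z')=-\kappa(z,z')$. The extra vanishing needed for $b=0$ is automatic: there $s_\alpha z=z$, so $\kappa$ vanishes, and $(a_\mu+a_{s_\alpha\mu})\Delta_k$ is $s_\alpha$-invariant. Thus (D2) is preserved as well. Our involution fixes leading coefficients, so it is unipotent on $\D_k$. It is therefore the identity.
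\end{proof}

Suppose that $|k|<1$ and that $p$ is small. Then $a_\mu\Delta_k$ is holomorphic over the segment from $0$ to $-\mu$. Shifting contours and using (iii), we see that each $D_\omega$ is self-adjoint for
\begin{equation}\label{eq:pairing}
\int\varphi(z)\varphi'(z^{-1})\Delta_k(z)\,dz,
\end{equation}
the integral being over the compact torus.

\subsection{The Macdonald limit}\label{sub:mac}
At $p=0$, the operator $S_\gamma$ is a Demazure--Lusztig operator plus a scalar. Hence $D_\omega$ comes from an element of the affine Hecke algebra that preserves invariants, and so is a Macdonald operator. We use the following standard facts \cite[Chapters 4 and 5]{Mac}.

A Macdonald operator $\sum a_\mu\tau^\mu$ is determined by its \defn{symbol} $\sigma\in\C[Q^\vee]^W$. This is defined by $\sum_\mu a_\mu(0)q^{\pr{\eta,\mu}}=\sigma(q^\eta k^{-\rho})$, where $a_\mu(0)$ is the limit of $a_\mu$ as $z^\alpha\to0$ for all $\alpha\in R_+$. By triangularity, the symbols of the $D_\omega$ span $\C[Q^\vee]^W$. For a dominant weight $\lambda$, let $P_\lambda$ be the monic Macdonald polynomial with lowest weight $-\lambda$. It has eigenvalue $\sigma(q^{-\lambda}k^{-\rho})$, and is regular at $q=0$. If $0<|q|,|k|<1$, then these joint eigenvalues are distinct, and the $P_\lambda$ have non-zero norms for \eqref{eq:pairing}.

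\subsection{Extension to $s=t=0$}

\begin{proposition}\label{prop:hartogs}
There are operators $\bD_\omega$ on $\Z[q^{\pm1}][T]^W[[s,t]]$, symmetric in $s$ and $t$, such that for either choice of $k$,
\begin{equation}\label{eq:bD}
\bD_\omega=L_{k'}\Big(D_\omega+\sum_{\omega'<\omega}u_{\omega'}D_{\omega'}\Big)L_{k'}^{-1}\quad\text{with }u_{\omega'}\in\Q(q,k)[[p]].
\end{equation}
At $s=t=0$, they are triangular on the orbit sums of the $z^{-\lambda}$, with diagonal entries $q^{-\pr{\lambda,\omega}}$.
\end{proposition}

\begin{proof}
Fix $q$ and $\omega$. By Proposition \ref{prop:Dk}(ii), the space $\D\coloneqq L_{k'}\D_kL_{k'}^{-1}$ is the same for $k=s$ and $k=t$. In both cases, the conjugate of $D_\omega$ has leading coefficient
\begin{equation}\label{eq:lead}
\prod_{\alpha\in R_+}\ \prod_{0\leq j<\pr{\alpha,\omega}}\frac{(sq^jz^\alpha;p)(tq^jz^\alpha;p)}{\theta(q^jz^\alpha)}.
\end{equation}
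Let $Y$ be the compact torus over $N\rho^\vee$ for a large $N$, and let $(s,t)$ lie in a small bidisc. The average of \eqref{eq:lead} over $Y$ is close to $1$, and equals $1$ if $p=0$. The same holds for every $\omega'<\omega$. There is consequently a unique $\bD_\omega\in\D$ that is supported in $\conv(W\omega)$, has leading coefficient \eqref{eq:lead}, and whose coefficients at all dominant $\omega'<\omega$ have average zero over $Y$. It has the form \eqref{eq:bD} and is symmetric in $s,t$.

For $z$ near $Y$, formula \eqref{eq:bD} shows that the coefficients of $\bD_\omega$ are holomorphic in $(s,t)$ away from $k=0$ and the zeros of the $\theta(\xi)$. The latter form finitely many curves $k^j=p^a$ with $0<a<j$. No curve arises from both choices of $k$. Indeed, $\log|s|/\log|p|$ and $\log|t|/\log|p|$ would both be constant on it, while their sum is $1+\log|q|/\log|p|$. The coefficients are thus holomorphic off a discrete set, and extend to the bidisc by Hartogs' theorem.

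Take $k=t$ and expand in $p$. Each $\RR(\gamma)$ preserves Laurent polynomials over $\Z((t))[q^{\pm1}]$, order by order. The averages over $Y$, and hence the $u_{\omega'}$, have coefficients in the same ring. This proves integrality. At $s=0$, the symbol of $\bD_\omega$ is a multiple of the orbit sum of $\omega$. The diagonal entries are then $\sum_{\mu\in W\omega}q^{-\pr{\lambda,\mu}}t^{\pr{\rho,\omega-\mu}}$, and we set $t=0$.
\end{proof}

The operators meant in (T3) are the $L_t^{-1}\bD_\omega L_t$.

\section{The eigenfunctions}\label{sec:eigen}

This section constructs the joint eigenfunctions as formal series, and shows that they have no pole at $q=0$. We then prove convergence, continue the eigenfunctions to all of $T$, and find an identity that they satisfy on each mirror. The symmetry between $p$ and $q$ is a consequence.

\subsection{Formal eigenfunctions}
If $\lambda\neq\lambda'$, then $q^{-\pr{\lambda,\omega}}-q^{-\pr{\lambda',\omega}}$ is a unit in $\Z((q))$ for some $\omega$. The $\bD_\omega$ therefore have a unitriangular joint eigenbasis at $s=t=0$. As they commute, each basis vector deforms order by order to a unique joint eigenfunction
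\[
\Psi_\lambda\in\Z((q))[T]^W[[s,t]]
\]
in which $z^{-\lambda}$ has coefficient $1$. It is symmetric in $s$ and $t$.

The same recursion can be run in powers of $p$, at fixed $k$. By Subsection \ref{sub:mac} and uniqueness, $\Psi_\lambda=P_\lambda+O(p)$, and the coefficient of each $p^j$ is a Laurent polynomial on $T$ whose coefficients are rational in $q,k$ and regular for $0<|q|,|k|<1$. We denote coefficients of $p^j$ by a superscript $(j)$.

Fix $\lambda$ and $k$, and put $f\coloneqq\Psi_\lambda/L_{k'}$, so that $D_\omega f=\eps_\omega f$. For a dominant alcove $C$, let $F_C\coloneqq\RR_Cf$. Theorem \ref{thm:KH} gives
\begin{equation}\label{eq:period}
\tau^\omega F_{C+\omega}=\eps_\omega F_C,\qquad\eps_{\omega+\omega'}=\eps_\omega\eps_{\omega'}.
\end{equation}
In the next two lemmas we rescale $f$ so that its own coefficient of $z^{-\lambda}$ is $1$. This does not affect the conclusions.

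\subsection{Regularity at $q=0$}

\begin{lemma}\label{lem:q0}
Each $f^{(j)}$ is regular at $q=0$. There is $\varrho>0$, independent of $\lambda$, such that all $\eps^{(0)}_\omega$ are non-zero for $0<|q|,|k|<\varrho$.
\end{lemma}

\begin{proof}
Work over $\Q(k)((q))$. For $y\in\mathfrak a$, give $q^iz^\eta$ the degree $i+\pr{\eta+\lambda,y}$, and let $v_y(\varphi)$ be the least degree of a term of $\varphi$. If $\gamma(y)=0$, then no $\RR(\gamma)^{(i)}$ lowers $v_y$. We prove by induction on $j$ that
\begin{equation}\label{eq:claim}
v_y(F_C^{(j)})\geq0\quad\text{for all dominant alcoves $C$ and all $y\in\overline C$}.
\end{equation}
The case $C=A$, $y=0$ is the first assertion. For $j=0$, \eqref{eq:claim} follows from Lemma \ref{lem:RC}(i). Indeed, $P_\lambda$ is regular at $q=0$ and has weights in $-\conv(W\lambda)$, while multiplication by a ratio $(1-cz^\gamma)/(1-z^\gamma)$ with $c\in\Q(k)^\times$ changes no $v_y$.

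Assume \eqref{eq:claim} in orders below $j$, and let $m$ be the infimum of its left-hand side in order $j$. There are finitely many dominant alcoves up to translation by the finitely generated monoid $Q^\vee_+$. So $m$ is finite by \eqref{eq:period}, and it is attained at a vertex of an alcove. Suppose that either $j=m=0$, or $j>0>m$.

Let $y$ be strictly dominant. For each alcove $C$ with $y\in\overline C$, collect the terms of degree $m$ in $F_C^{(j)}$ and erase the powers of $q$. This gives a Laurent polynomial $H_C$. When $C'$ lies above $C$ across a wall through $y$ with direction $\alpha\in R_+$, the inductive hypothesis gives
\begin{equation}\label{eq:Hrel}
H_{C'}=\frac{1-kz^\alpha}{1-z^\alpha}H_C-\frac{(1-k)(1-\xi z^\alpha)}{(1-\xi)(1-z^\alpha)}\,s_\alpha H_C.
\end{equation}
We claim that $H_{C_0}$ is a multiple of $z^{-\lambda}$, where $C_0$ is the lowest alcove at $y$. For $d\in\mathfrak a$, let $\ord_d$ be the monomial valuation with $\ord_dz^\eta=\pr{\eta,d}$. If $d$ points from $y$ into $C$, then $\ord_dH_C\geq-\pr{\lambda,d}$ by minimality of $m$. Iterating \eqref{eq:Hrel} gives $H_C=\sum_wb_w\cdot wH_{C_0}$, with $\ord_db_w\geq0$ and $\ord_db_1=0$. For each $w\neq1$ that occurs, $w^{-1}d$ points into an alcove closer to $C_0$, and $\pr{\lambda,w^{-1}d}\leq\pr{\lambda,d}$. Induction on the distance from $C_0$ to $C$ now gives $\ord_dH_{C_0}\geq-\pr{\lambda,d}$ for every $d$. This proves the claim.

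Let $c_C$ be the coefficient of $q^mz^{-\lambda}$ in $F^{(j)}_C$. Apply the claim at a general point of a wall. Then \eqref{eq:Hrel} gives
\begin{equation}\label{eq:cC}
c_{C'}=c_C\ \text{ if }\pr{\lambda,\alpha^\vee}>0,\qquad c_{C'}=\frac{k-\xi}{1-\xi}\,c_C\ \text{ if }\pr{\lambda,\alpha^\vee}=0.
\end{equation}
Note also that $\hat\eps_\omega\coloneqq q^{\pr{\lambda,\omega}}\eps_\omega$ is the coefficient of $z^{-\lambda}$ in $F_{A+\omega}$.

If $j=0$, then $c_A=1$. So the value of $\hat\eps^{(0)}_\omega$ at $q=0$ is a product of the factors in \eqref{eq:cC}, each of which is $1$ at $k=0$. Moreover, $\hat\eps^{(0)}_\omega=\sum_\mu a_\mu(0)q^{\pr{\lambda,\omega-\mu}}$, where the $a_\mu(0)$ depend only on $k$ and are regular at $k=0$. Letting $\omega$ run over generators of $Q_+^\vee$ gives the second assertion.

If $j>0>m$, then $c_A=0$, so all $c_C$ vanish. Hence $\hat\eps^{(j)}_\omega$ has $q$-order greater than $m$, and all $H_C$ vanish at all strictly dominant points. Applying \eqref{eq:period} with $\omega$ strictly dominant, we find $v_y(F_C^{(j)})>m$ for every $C$ and $y\in\overline C$. This contradiction proves \eqref{eq:claim}.
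\end{proof}

\subsection{Convergence}
Choose a strictly dominant $\omega_0$ such that the $\omega\leq\omega_0$ generate $Q^\vee_+$. Let $\mathcal X_N$ be the Banach space of bounded invariant holomorphic functions on the part of $T$ over the interior of $N\conv(W\omega_0)$.

\begin{lemma}\label{lem:conv}
After shrinking $\varrho$ independently of $\lambda$, the following holds. Let $q$ range over a circle and $k$ over a compact set, with $0<|q|,|k|<\varrho$, and let $N$ be large. For small $p$, the series $f$ converges uniformly in $\mathcal X_{N+1}$, the $\eps_\omega$ converge, and $f$ spans its joint eigenspace in $\mathcal X_{N+1}$.
\end{lemma}

\begin{proof}
By the maximum principle and $W$-invariance, the norm of $\mathcal X_N$ can be computed near the torus over $N\omega_0$. The coefficients of our operators have no poles there. So for $\omega\leq\omega_0$, the maps $D_\omega:\mathcal X_{N+1}\to\mathcal X_N$ are bounded and holomorphic in small $p$.

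Let $D$ be the Macdonald operator with leading coefficient $\cc^k_{\omega_0}|_{p=0}$ whose symbol is a multiple of the orbit sum of $\omega_0$. Near the same torus, its leading coefficient is close to $1$ and its other coefficients are small, provided that $\varrho$ is small and $N$ is large. Hence $\|\varphi\|_{N+1}\leq2\|D\varphi\|_N$, and so
\begin{equation}\label{eq:apriori}
\|\varphi\|_{N+1}\leq c\,\Big(\|\varphi\|_N+\sum_{\omega\leq\omega_0}\|(D^{(0)}_\omega-\eps^{(0)}_\omega)\varphi\|_N\Big).
\end{equation}
Consider the map
\[
J:(\varphi,(e_\omega))\longmapsto\big((D^{(0)}_\omega-\eps_\omega^{(0)})\varphi-e_\omega P_\lambda\big)_{\omega\leq\omega_0},
\]
where $e_\omega\in\C$ and $\varphi\in\mathcal X_{N+1}$ has no $z^{-\lambda}$ term. Pairing with the Macdonald polynomials shows that $J$ is injective. By \eqref{eq:apriori} and Montel's theorem, $J$ is bounded below, uniformly in $q$ and $k$.

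The eigenvalue equations at order $p^j$ now show that $x_j\coloneqq\|f^{(j)}\|_{N+1}+\sum_{\omega\leq\omega_0}|\eps_\omega^{(j)}|$ satisfies
\[
x_j\leq\sum_{1\leq i\leq j}c^{\,i+1}x_{j-i}+c\sum_{0<i<j}x_ix_{j-i}
\]
for some constant $c$. The corresponding majorant solves a quadratic equation, and so converges. Finally, if $\varphi$ is in the joint eigenspace and has no $z^{-\lambda}$ term, then $\|J(\varphi,0)\|=O(p)\|\varphi\|_{N+1}$. Thus $\varphi=0$.
\end{proof}

\subsection{Continuation and the reflection identity}

\begin{proposition}\label{prop:reflect}
In the setting of Lemma \ref{lem:conv}, the function $\Psi_\lambda$ extends holomorphically to $T$ for small $p$. For $\alpha\in R$ and $a,b\in\Z$, the identity
\begin{equation}\label{eq:reflect}
f(z)=k^{h_\alpha ab}f(q^{-b\alpha^\vee}z)\qquad\text{on }z^\alpha=p^aq^b
\end{equation}
holds between meromorphic functions of $z$ and the parameters.
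\end{proposition}

\begin{proof}
Choose representatives $C$ for the alcoves modulo $Q^\vee$, all far from the boundary of the dominant chamber. Let $\mathbf F$ be the vector with entries $F_C\circ w_C$. Given a large ball in $\mathfrak a$ centered in $A$, this vector is holomorphic over the ball once $p$ is small. Since $\eps_\omega\neq0$, \eqref{eq:period} makes every $F_{C'}\circ w_{C'}$ a scalar multiple of an entry of $\mathbf F$. By \eqref{eq:fold} and the fact that $\RR(\gamma)\RR(-\gamma)$ is scalar, each simple affine root $\gamma$ gives a relation
\begin{equation}\label{eq:system}
\mathbf F(s_\gamma z)=M_\gamma(z^\gamma)\mathbf F(z).
\end{equation}
The entries of $M_\gamma(u)$ are linear combinations of $\theta(u)/\theta(ku)$ and the $\theta(\xi u)/\theta(ku)$, with coefficients holomorphic at $p=0$.

Use \eqref{eq:system} to extend $\mathbf F$ meromorphically over the images of the ball under the simple affine reflections. The extensions agree, as the overlaps are convex and meet the ball. The images cover a concentric ball whose radius is larger by a fixed amount. Repeating, we extend $\mathbf F$ to $T$.

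Iterating \eqref{eq:system} along a minimal gallery shows that $f\prod_i\theta(kz^{\gamma_i})$ is holomorphic over the closure of a dominant alcove $C$. There $|z^{\gamma_i}|\leq1$, so the factors $(kz^{\gamma_i};p)$ do not vanish. The remaining factors $(p/(kz^{\gamma_i});p)$ are distinct factors of $L_{k'}$. Hence $\Psi_\lambda$ is holomorphic on $T$, with bounds on compact sets that are uniform in the parameters.

It suffices to prove \eqref{eq:reflect} for generic parameters with $|p|\notin|q|^\Q$. By \eqref{eq:system}, no $F_C$ then has a pole along a mirror. By $W$-invariance we may assume that $a,b\geq1$, and that $z$ is a very general point of the mirror lying over a dominant alcove $C$. We use induction on the length of $C$. By Lemma \ref{lem:RC}(iii), the residue of $F_C=\RR_Cf$ at $z$ is
\[
0=\sum_{\{\mu,\mu'\}}\operatorname{Res}r_\mu\cdot\big(f(q^\mu z)-k^{h_\alpha ab'}f(q^{\mu'}z)\big).
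\]
The pairs not containing $0$ contribute nothing, by Lemma \ref{lem:RC}(i) and induction. The affine root $(\alpha,-b)$ is among the $\gamma_i$, so $\operatorname{Res}r_0\neq0$. The remaining pair gives \eqref{eq:reflect}.
\end{proof}

The identity \eqref{eq:reflect} is an elliptic relative of Chalykh's quasi-invariance conditions \cite{Cha1}.

\subsection{The symmetry between $p$ and $q$}
Let $\mathcal O\subset\Z((q))[[s,t]]$ be the ring of integral power series in $p,q,s,t$. The monomial $t^as^bq^c$ lies in $\mathcal O$ if and only if $a$, $b$, $a+c$ and $b+c$ are non-negative.

\begin{theorem}\label{thm:Psi}
The coefficients of $\Psi_\lambda$ lie in $\mathcal O$ and are symmetric in $p$ and $q$. For fixed small $q$, the series converges for small $(s,t)$ and all $z\in T$, and \eqref{eq:reflect} holds there for both couplings.
\end{theorem}

\begin{proof}
Lemma \ref{lem:q0} gives $a+c\geq0$ when $k=s$, and $b+c\geq0$ when $k=t$. Proposition \ref{prop:reflect} bounds $\Psi_\lambda$ when $|s|$ and $|t|$ take suitable positive values. Since no negative powers of $s$ and $t$ occur, Cauchy's estimates give convergence in a bidisc. The identity theorem extends \eqref{eq:reflect} to it. In the same way, for fixed $k$, the series converges in a bidisc in $(p,q)$.

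Let $\tilde D_\omega$ be obtained from $D_\omega$ by exchanging $p$ and $q$. It commutes with every $D_{\omega'}$, by Lemma \ref{lem:RC}(ii) and the symmetry of $\pr{B(\mu),\nu}$. We claim that $L_{k'}\tilde D_\omega f$ is holomorphic for generic parameters. On $z^\alpha=p^aq^b$ we have $p^{-a\alpha^\vee}z=s_\alpha(q^{-b\alpha^\vee}z)$. So \eqref{eq:reflect} is symmetric in $p$ and $q$, and Lemma \ref{lem:RC}(iii) excludes poles along mirrors. Any other pole of a coefficient of $L_{k'}\tilde D_\omega L_{k'}^{-1}$ lies on a hypersurface $k'p^aq^bz^\alpha=1$ with $b\geq0$. By Proposition \ref{prop:Dk}(ii), the same is true with $k$ in place of $k'$. The two families of hypersurfaces have no common component, which proves the claim.

By Lemma \ref{lem:conv}, $\tilde D_\omega f$ is a multiple of $f$ when $p$ is small in terms of $q$. By analytic continuation, this holds throughout the bidisc in $(p,q)$. Exchanging $p$ and $q$ in $f$ thus produces a joint eigenfunction of the $D_\omega$ that is holomorphic at $p=0$. Its constant term is a multiple of a Macdonald polynomial, which is $P_\lambda$, as one sees at $q=0$. The injectivity of $J$ now identifies this eigenfunction with $f$, order by order.
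\end{proof}

\section{Sewing in a disc}\label{sec:disc}

We now evaluate the eigenfunctions at $t^{\rho^\vee}$. The value appears to have infinitely many polar curves through $s=t=0$, and we first show that they cancel. We then determine its behavior at $t=0$ when $s$ is a power of $q$, by following the eigenfunction across one wall at a time. The general case follows by interpolation.

\subsection{Statement}
Put
\[
\Phi_\lambda\coloneqq\Psi_\lambda/L_{pq},\qquad E_\lambda\coloneqq t^{\pr{\lambda,\rho^\vee}}\Phi_\lambda(t^{\rho^\vee}),\qquad X_\alpha\coloneqq q^{\pr{\lambda,\alpha^\vee}}s^{\hgt\alpha^\vee}.
\]
A priori, $E_\lambda$ is only an element of $\Z((t))[[p,q]]$.

\begin{theorem}\label{thm:E}
The series $E_\lambda$ lies in $\mathcal O$, has constant term $1$, and satisfies
\begin{equation}\label{eq:E}
E_\lambda\big|_{t=0}=\prod_{\alpha\in R_+}\varpi_\alpha^{\,\hgt\alpha-1}\,\frac{(sX_\alpha;q)}{(qX_\alpha;q)},\qquad
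\varpi_\alpha\coloneqq\frac{(qX_\alpha/s;q)(sX_\alpha;q)}{(X_\alpha;q)(qX_\alpha;q)}.
\end{equation}
\end{theorem}

For the rest of the section, fix a real $q$ with $0<q<\varrho$. By Theorem \ref{thm:Psi}, $E_\lambda$ is a meromorphic function of small $(s,t)$ with $t\neq0$.

\subsection{Cancellation of poles}

\begin{proposition}\label{prop:nopoles}
The function $E_\lambda$ is holomorphic for small $(s,t)$ with $t\neq0$.
\end{proposition}

\begin{proof}
The possible poles are the curves $t^{\hgt\alpha}=p^iq^j$ with $i,j\geq1$. Take a very general point of one of them, with $t=t_0$. We fix $p$ and let $t=t_0e^\vartheta$ vary. Let $N$ be the order of $t_0$ modulo $p^\Z q^\Z$. Then $t_0^N=p^aq^b$ with $a,b\geq1$. Put
\[
R'\coloneqq\{\alpha\in R:\hgt\alpha\equiv0\bmod N\},\qquad R''\coloneqq\{\beta\in R:\hgt\beta\equiv-1\bmod N\}.
\]
The Weyl group $W'$ of $R'$ preserves $R''$. The function $L_{pq}(t^{\rho^\vee})$ vanishes to order $|R'_+|$ at $\vartheta=0$. We must show that $\Psi_\lambda(t^{\rho^\vee})$ vanishes to at least this order.

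Use the coupling $k=t$. For $w\in W'$, the vector $\mu_w\coloneqq\frac bN(w\rho^\vee-\rho^\vee)$ lies in $Q^\vee$. For $\zeta$ near $0$ in the Lie algebra of $T$, define
\[
f_w(\zeta,\vartheta)\coloneqq t^{-\frac aN\pr{B(\mu_w),\rho^\vee}}f\big(q^{\mu_w}t_0^{\rho^\vee}e^\zeta\big).
\]
Let $\alpha\in R'$. If $\alpha(\zeta)=0$, the argument of $f$ lies on the mirror $z^\alpha=p^{a'}q^{b'}$, where $a'=\frac aN\hgt\alpha$ and $b'=\frac bN\hgt(w^{-1}\alpha)$. Also $\mu_{s_\alpha w}=\mu_w-b'\alpha^\vee$. So \eqref{eq:reflect} says that $f_w=f_{s_\alpha w}$ on $\alpha(\zeta)=0$.

The poles of $f$ come from the factors $1-p^iq^jt^{-1}z^{-\beta}$ of $L_s$, with $i,j\geq1$. Such a factor vanishes at $(\zeta,\vartheta)=0$ exactly when $\beta\in R''$, $i=\frac aN(\hgt\beta+1)$ and $j=\frac bN(\hgt(w^{-1}\beta)+1)$. Near the origin, $f_w$ therefore has at most simple poles, along the hyperplanes $\beta(\zeta)+\vartheta=0$ with $\beta\in R''$, $\beta>0$ and $w^{-1}\beta>0$. Set
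\[
\pi_w\coloneqq\prod_{\beta\in R'':\ w^{-1}\beta>0}(\beta(\zeta)+\vartheta).
\]
Then $\pi_wf_w$ is holomorphic, and agrees with $\pi_{s_\alpha w}f_{s_\alpha w}$ on $\alpha(\zeta)=0$. Hence
\[
\sum_{w\in W'}\operatorname{sgn}(w)\,\pi_wf_w\quad\text{is divisible by}\quad\prod_{\alpha\in R'_+}\alpha(\zeta).
\]

Restrict to the line $\zeta=\vartheta\rho^\vee$, which lies in no polar hyperplane of any $f_w$. If $w\neq1$, there is a simple root $\alpha_i$ of $R$ with $w^{-1}(-\alpha_i)>0$. Since $-\alpha_i\in R''$, the polynomial $\pi_w$ vanishes on the line. Only $\pi_1f_1$ survives, and it is a unit times $\Psi_\lambda(t^{\rho^\vee})$.
\end{proof}

\subsection{Initial forms at integral coupling}
In this subsection and the next two, $k=s=q^m$ for an integer $m\geq2$. Write
\[
M\coloneqq m-1,\qquad x\coloneqq\lambda+m\rho,
\]
so that $t=pq^{-M}$ and $X_\alpha=q^{\pr{x,\alpha^\vee}}$. The poles of $f=\Psi_\lambda/L_t$ now lie on the mirrors $z^\alpha=p^aq^b$ with $a\geq1$ and $b\geq-M$. They are simple for very general $p$.

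\begin{lemma}\label{lem:special}
For $a,b\geq1$, the function $f(z)-k^{h_\alpha ab}f(q^{-b\alpha^\vee}z)$ is regular along $z^\alpha=p^aq^b$. Consequently, $\Theta f$ is holomorphic for small $p$ and $z\in T$, where $\Theta\coloneqq\prod_{\alpha\in R_+}\prod_{|j|\leq M}\theta(q^jz^\alpha)$.
\end{lemma}

\begin{proof}
Let $k$ vary near $q^m$, and put $u=p^aq^bz^{-\alpha}$. Near a very general point of the mirror, both terms become holomorphic after multiplication by $1-q^mu/k$. By \eqref{eq:reflect}, the resulting difference is divisible by $1-u$. Now set $k=q^m$. If $b>M$, the second term is regular by itself, and hence so is the first.
\end{proof}

\begin{lemma}\label{lem:growth}
Write $\Theta f=\sum c_{j,\eta}p^jz^\eta$. For any $y\in\mathfrak a$ and any bound, only finitely many non-zero terms have $j+\pr{\eta,y}$ below that bound.
\end{lemma}

\begin{proof}
Let $p\to0$ through powers of $q$. Consider points $z$ lying over barycenters of alcoves at distance $O(\log p^{-1})$ from $A$. At such points, $|z^\gamma|$ stays away from $q^\Z$ on the logarithmic scale and lies between two fixed powers of $p$. The matrices in \eqref{eq:system} are therefore uniformly bounded. Reaching $z$ from $A$ takes $O(\log p^{-1})$ steps, so $|f(z)|$ is bounded by a power of $p^{-1}$. So is $|\Theta(z)|$. By the maximum principle, the same holds for $\Theta f$ on the torus $|z^\eta|=p^{\pr{\eta,y}}$. Thus $j+\pr{\eta,y}$ is bounded below on non-zero terms. Since this holds for every $y$, the lemma follows.
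\end{proof}

Let $y\in\mathfrak a$, and let $p\to0$ through positive values. By the lemma, a suitable power of $p$ times $f(p^yz)$ tends to a non-zero rational function $\ini_yf$. It is the quotient of the initial forms of $\Theta f$ and $\Theta$, which are Laurent polynomials. We define $\ini_y\Phi_\lambda$ in the same way, using
\begin{equation}\label{eq:Phif}
\Phi_\lambda=f\prod_{\beta\in R}\prod_{j=0}^M(pq^{-j}z^\beta;p).
\end{equation}
For strictly dominant $y$, let $R_y$ be the set of positive roots with $\pr{\alpha,y}\in\Z$, let $\rho_y$ be their half-sum, and put
\begin{equation}\label{eq:psi}
\psi_y\coloneqq z^{M\rho_y-m\rho}\cdot\ini_y\Phi_\lambda\cdot\prod_{\alpha\in R_y}\prod_{j=1}^M(1-q^jz^{-\alpha}).
\end{equation}
Half-integral exponents are understood on a finite cover of $T$.

\begin{lemma}\label{lem:psi}
The function $\psi_y$ is a finite sum of monomials, and
\begin{equation}\label{eq:qi}
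\psi_y(z)=\psi_y(q^{-b\alpha^\vee}z)\quad\text{on }z^\alpha=q^b,\qquad\alpha\in R_y,\ 1\leq b\leq M.
\end{equation}
If $y$ lies on no wall, then all exponents of $\psi_y$ lie in $-Wx$.
\end{lemma}

\begin{proof}
By \eqref{eq:Phif}, we have
\begin{equation}\label{eq:psi2}
\psi_y=\mathrm{const}\cdot z^{-m\delta(y)}\ini_yf\cdot\Omega_y,\qquad\Omega_y\coloneqq\prod_{\alpha\in R_y}\prod_{|j|\leq M}(q^{j/2}z^{\alpha/2}-q^{-j/2}z^{-\alpha/2}),
\end{equation}
and $\Omega_y$ is a monomial times $\ini_y\Theta$. This gives the first assertion.

Let $\pr{\alpha,y}=a\in\Z$. Then $\pr{\delta(y),\alpha^\vee}=h_\alpha a$, because $y$ differs by a coweight from a point fixed by $s_\alpha$. By Lemma \ref{lem:special}, the function $\varphi=z^{-m\delta(y)}\ini_yf$ is such that $\varphi(z)-\varphi(q^{-b\alpha^\vee}z)$ is regular along $z^\alpha=q^b$. Since $s_\alpha\Omega_y=-\Omega_y$, the functions $\Omega_y(z)$ and $\Omega_y(q^{-b\alpha^\vee}z)$ vanish there with the same derivative. This gives \eqref{eq:qi}.

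If $y\in A$, the coefficients $a_\mu(p^yz)$ of $D_\omega$ tend to the constants $a_\mu(0)$ of Subsection \ref{sub:mac}. Each exponent $\eta$ of $\ini_yf$ therefore satisfies $\sigma(q^{\eta-m\rho})=\sigma(q^{-x})$ for all $\sigma\in\C[Q^\vee]^W$. In other words, $\eta-m\delta(y)\in-Wx$. By Lemma \ref{lem:RC}(ii), $z^{-mB(\nu)}f(p^\nu z)$ satisfies the same eigenvalue equations as $f$, for every coweight $\nu$. Together with $W$-invariance, this extends the conclusion to every alcove.
\end{proof}

\subsection{Crossing the walls}

\begin{proposition}\label{prop:walls}
For very general dominant $y$, we have
\[
\lim_{p\to0}p^{\pr{\lambda,y}}\Phi_\lambda(p^yz)=z^{-\lambda}\prod_{\alpha\in R_+}\varpi_\alpha^{\lfloor\pr{\alpha,y}\rfloor}.
\]
\end{proposition}

\begin{proof}
We follow the initial form of $\Phi_\lambda$ along the segment from $0$ to $y$. It is $P_\lambda$ at $0$, and so $z^{-\lambda}$ just afterwards. The power of $p$ varies continuously, with gradient the exponent of the initial form. So it suffices to determine the latter.

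Inside an alcove, the initial form could change only at a point where it acquires a second exponent $\eta$, with $\pr{\eta,y}<-\pr{\lambda,y}$. This is impossible, since $\eta\in m\rho-Wx$ by Lemma \ref{lem:psi}, and $x$ is dominant.

Now let the segment meet a wall at $y'$, with $R_{y'}=\{\alpha\}$. As $y$ is very general, the exponents of $\psi_{y'}$ differ by multiples of $\alpha$. Thus
\[
\psi_{y'}=z^{-x+M\alpha/2}\sum_{i=0}^lc_iz^{-i\alpha},\qquad c_l\neq0,
\]
where $c_0z^{-\lambda}$ is the initial form before the wall. By \eqref{eq:psi}, the initial form after the wall is $(-1)^Mq^{-Mm/2}c_l\,z^{-\lambda+(M-l)\alpha}$. Lemma \ref{lem:psi} gives $x-(M-l)\alpha\in Wx$. Comparing lengths, $M-l$ is $0$ or $n_\alpha\coloneqq\pr{x,\alpha^\vee}$. Since $n_\alpha>M$, we have $l=M$.

Put $v_i\coloneqq q^{(M-2i-n_\alpha)/2}$; these are distinct numbers greater than $1$. Condition \eqref{eq:qi} reads $\sum_ic_i(v_i^b-v_i^{-b})=0$ for $1\leq b\leq M$. This is a Vandermonde system in the $v_i+v_i^{-1}$, whose solution is
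\[
c_i^{-1}=\mathrm{const}\cdot(v_i-v_i^{-1})\prod_{j\neq i}(v_i+v_i^{-1}-v_j-v_j^{-1}).
\]
It follows that
\[
(-1)^Mq^{-Mm/2}\,\frac{c_M}{c_0}=\prod_{j=1}^M\frac{1-q^{n_\alpha-j}}{1-q^{n_\alpha+j}}=\varpi_\alpha.\qedhere
\]
\end{proof}

\subsection{The last vertex}
We have $t^{\rho^\vee}=p^{\rho^\vee}z_*$, where $z_*\coloneqq q^{-M\rho^\vee}$. The initial form at $y=\rho^\vee$ is governed by the following known result.

\begin{theorem}[Chalykh \cite{Cha1}, Chalykh--Etingof \cite{CE}]\label{thm:BA}
For a generic complex weight $x$, there is a unique finite sum $\psi$ of monomials $z^{M\rho-x-\beta}$, with $\beta$ in the root lattice, such that its exponents lie in $-x+M\conv(W\rho)$, the coefficient of $z^{M\rho-x}$ is $1$, and \eqref{eq:qi} holds for all $\alpha\in R_+$. It satisfies
\begin{equation}\label{eq:BA}
z_*^{\,x-M\rho}\,\psi(z_*)=\prod_{\alpha\in R_+}\prod_{j=1}^M\frac{1-q^{j+M\hgt\alpha}}{1-q^{j+\pr{x,\alpha^\vee}}}.
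\end{equation}
\end{theorem}

This $\psi$ is the Baker--Akhiezer function, divided by its leading coefficient. Existence and uniqueness are \cite[Proposition 3.1 and Theorem 3.7]{Cha1}. Formula \eqref{eq:BA} is the evaluation \cite[Proposition 3.16]{CE} combined with the duality \cite[Theorem 4.7]{Cha1}.

\begin{proposition}\label{prop:special}
For $s=q^m$, the function $E_\lambda$ is holomorphic at $t=0$ and satisfies \eqref{eq:E}.
\end{proposition}

\begin{proof}
All alcoves at $\rho^\vee$ are dominant. By Proposition \ref{prop:walls} and \eqref{eq:psi}, the Newton polytope of $\psi_{\rho^\vee}$ is therefore $-x+M\conv(W\rho)$, and the coefficient of $z^{M\rho-x}$ is $\prod_\alpha\varpi_\alpha^{\hgt\alpha-1}$. Let $\psi$ be the quotient of $\psi_{\rho^\vee}$ by this coefficient. Our $x$ is not generic, but we claim that \eqref{eq:BA} still holds.

By \eqref{eq:psi2} and the end of the proof of Lemma \ref{lem:psi}, $\psi/\Omega_{\rho^\vee}$ is a joint eigenfunction of the Macdonald operators with eigenvalues $\sigma(q^{-x})$. Expand it as $z^{-x-m\rho}\sum_{\beta\geq0}b_\beta z^{-\beta}$. The eigenvalue equations express $(\sigma(q^{-x})-\sigma(q^{-x-\beta}))b_\beta$ through earlier coefficients, and $x+\beta\notin Wx$ for $\beta>0$. Hence the $b_\beta$ are the values of fixed rational functions of $q^x$, regular at every $x=\lambda+m\rho$. As $\lambda$ varies, these points are Zariski dense. The same rational functions therefore define a function with the properties in Theorem \ref{thm:BA} for generic $x$. The claim follows by specialization.

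By Lemma \ref{lem:growth} and \eqref{eq:Phif}, $E_\lambda$ is meromorphic at $p=0$. The product in \eqref{eq:psi} does not vanish at $z_*$. So the limit of $E_\lambda$ is
\[
z_*^\lambda\,(\ini_{\rho^\vee}\Phi_\lambda)(z_*)=\prod_{\alpha\in R_+}\varpi_\alpha^{\hgt\alpha-1}\prod_{j=1}^M\frac1{1-q^jX_\alpha},
\]
which is \eqref{eq:E} for $s=q^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
By Proposition \ref{prop:nopoles}, $E_\lambda$ has a Laurent expansion in $t$ whose coefficients are holomorphic near $s=0$. By Proposition \ref{prop:special}, the coefficients of negative powers vanish at $s=q^m$ for all large $m$, and hence identically. In the same way, \eqref{eq:E} holds for all small $s$. As $q$ ranges over an interval, these statements hold for the formal series.

The monomials $t^as^bq^c$ of $E_\lambda$ thus have $a,b\geq0$. They have $b+c\geq0$ because $E_\lambda\in\Z((t))[[p,q]]$. The symmetry $p\leftrightarrow q$ sends $(a,b,c)$ to $(a+c,b+c,-c)$, so $a+c\geq0$ as well. Finally, $E_\lambda|_{s=0}=t^{\pr{\lambda,\rho^\vee}}P_\lambda(t^{\rho^\vee})=1+O(t)$.
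\end{proof}

\begin{example}
For $G=\mathrm{SL}_2$, a direct computation gives
\[
\Psi_0=1-\frac{pq(1+t-t^2-q)}{(1-q)(1-qt)}(z^\alpha+z^{-\alpha})+O(p^2).
\]
Hence $E_0|_{t=0}=1+qs/(1-q)+O(s^2)$, in agreement with the value $(s^2;q)/(qs;q)$ given by \eqref{eq:E}.
\end{example}

\section{The TQFT and its Coulomb limit}\label{sec:tqft}

We now assemble the TQFT from the eigenfunctions. Its specialization at $t=0$ is read off from Theorem \ref{thm:E}, and a count of roots then separates the simply laced groups from the others.

\subsection{Proof of Main Theorem \ref{main:1}}
Put $e_\lambda\coloneqq K\Phi_\lambda$ and $N_\lambda\coloneqq(e_\lambda,e_\lambda)$. Up to a unit independent of $z$, $e_\lambda$ is $\Psi_\lambda/L_t$. So the $e_\lambda$ form a topological basis of $\V_1$, consisting of joint eigenfunctions for the coupling $s$ with distinct eigenvalues. By Weyl's integration formula, $(\cdot,\cdot)$ is a scalar multiple of \eqref{eq:pairing} with $k=s$. The $e_\lambda$ are therefore orthogonal.

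By Theorem \ref{thm:Psi}, $e_\lambda$ has coefficients in $\mathcal O$. It reduces to an irreducible character at $p=q=s=t=0$, so $N_\lambda$ is a unit of $\mathcal O$. Moreover, $e_\lambda$ is finite, and $\capp(e_\lambda)=t^{-\pr{\lambda,\rho^\vee}}K_0E_\lambda$. Define
\begin{equation}\label{eq:amplitude}
\I_{g,n}\coloneqq\sum_\lambda N_\lambda^{\,g-1}\left(\frac{t^{\pr{\lambda,\rho^\vee}}}{K_0E_\lambda}\right)^{2g-2+n}e_\lambda(z_1)\cdots e_\lambda(z_n),
\end{equation}
the sum being over dominant weights. By Theorem \ref{thm:E}, $K_0E_\lambda$ is a unit of $\mathcal O$. The sum therefore converges $t$-adically, involves only non-negative powers of $p,q,s,t^{1/2}$, and is symmetric in $p$ and $q$.

Axioms (T1) and (T3) are clear, and (T2) follows from orthogonality. For (T4), note that
\[
\varphi\star\varphi'=\sum_\lambda\frac{(e_\lambda,\varphi)(e_\lambda,\varphi')}{N_\lambda\capp(e_\lambda)}\,e_\lambda.
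\]
Modulo $s$, the $\Phi_\lambda$ are the Macdonald polynomials. So if $\varphi\star\varphi'$ is finite, this expansion has finitely many terms modulo each power of $s$. We may then apply $\capp$ termwise, and obtain $(\varphi,\varphi')$.

Conversely, consider any superconformal TQFT. By (T3), $\I_{0,3}=\sum_\lambda C_\lambda e_\lambda^{\otimes3}$ for some scalars $C_\lambda$. Axiom (T4) with $\varphi=\varphi'=e_\lambda$ gives $C_\lambda N_\lambda\capp(e_\lambda)=1$. This determines $\I_{0,3}$, and (T2) determines the other amplitudes. \qed

\subsection{Proof of Main Theorem \ref{main:2}}
Write $\mathcal E_d\coloneqq(qs^{d-1};q)/(s^d;q)$. At $t=0$ we have $p=0$ and $K=K_0=\Phi_0=1$, and only the term $\lambda=0$ of \eqref{eq:amplitude} survives. Macdonald's constant term identity, proved in general by Cherednik \cite{Ch2}, gives
\[
N_0\big|_{t=0}=\frac{(q;q)^r}{|W|\,(s;q)^r}\int\prod_{\alpha\in R}\frac{(z^\alpha;q)}{(sz^\alpha;q)}\,dz=\prod_{i=1}^r\mathcal E_{d_i}.
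\]
For $\lambda=0$ and $\hgt\alpha^\vee=d$, we have $\varpi_\alpha=\mathcal E_d/\mathcal E_{d+1}$ and $(sX_\alpha;q)/(qX_\alpha;q)=1/\mathcal E_{d+1}$. The factor of $\alpha$ in \eqref{eq:E} is thus $\mathcal E_d^{\hgt\alpha-1}\mathcal E_{d+1}^{-\hgt\alpha}$. Comparing with \eqref{eq:ed}, we get $E_0|_{t=0}=\prod_{d\geq2}\mathcal E_d^{-\mathsf e_d}$. Substitute both formulas in \eqref{eq:amplitude}. \qed

\subsection{Proof of Main Theorem \ref{main:3}}
Setting $q=0$ in Main Theorem \ref{main:2} gives
\[
\I^{\mathrm C}_{g,n}=\prod_{d\geq2}(1-s^d)^{-(g-1)\mathsf m_d-(2g-2+n)\mathsf e_d}.
\]
Suppose that $G$ is simply laced, so that $\hgt\alpha=\hgt\alpha^\vee$. The number of positive roots of height $d-1$ exceeds the number of height $d$ by $\mathsf m_d$ \cite{Kos}. Hence $\mathsf e_d=(d-1)\mathsf m_d$, and
\[
\I^{\mathrm C}_{g,n}=\prod_{i=1}^r(1-s^{d_i})^{-(2d_i-1)(g-1)-n(d_i-1)}.
\]
The degree of $\omega_\Sigma^{d_i}((d_i-1)Z)$ exceeds $2g-2$ by $(d_i-1)(2g-2+n)>0$. By Riemann--Roch, its space of sections has dimension $(2d_i-1)(g-1)+n(d_i-1)$. This proves the first assertion.

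Now let $G$ be arbitrary. The coroots of height two are the sums $\alpha_i^\vee+\alpha_j^\vee$ over the $r-1$ pairs of adjacent nodes in the Dynkin diagram. The corresponding root has height $2$ for a simple bond, and height $1+\ell$ for a multiple bond. Hence $\mathsf e_2=2-\ell$. Since $\mathsf m_2=1$, the coefficient of $s^2$ in $\I^{\mathrm C}_{0,3}$ is $\mathsf e_2-\mathsf m_2=1-\ell$. \qed

\begin{example}
For the pair of pants, the Coulomb limit is $1$ in type $A_1$ and $(1-s^3)^{-1}$ in type $A_2$. In types $E_8$, $B_2$ and $G_2$, it is respectively
\[
\prod_{d\in\{8,12,14,18,20,24,30\}}\frac1{(1-s^d)^{d-2}},\qquad
\frac{1-s^2}{(1-s^3)^2(1-s^4)},\qquad
\frac{(1-s^2)^2}{(1-s^4)^4(1-s^6)^2}.
\]
\end{example}

\end{document}
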